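\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,d}
\newcommand{\bx}{\mathbf x}
\newcommand{\bv}{\mathbf v}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Cap}{\operatorname{Cap}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\allowdisplaybreaks
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf A random Riemann mapping theorem and\\[3pt] sharp inequalities for point charges}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 15pt

\begin{center}
\begin{minipage}{12cm}
{\bf Abstract}
For every compact set of positive Newtonian capacity in $\R^n$, we construct a random map from the exterior of a ball to the exterior of the set. Like the planar Riemann map, it transports the equilibrium potential and the equilibrium measure, and it satisfies a mean value inequality for plurisubharmonic functions of any number of points. We deduce that for every $N$, the ball has the largest $N$-point Coulomb energy among all sets of given capacity or volume. We also obtain a rearrangement inequality of Brascamp--Lieb--Luttinger type for repulsive kernels. The P\'olya--Szeg\H{o} capacity ratio inequality is recovered as a corollary.
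\end{minipage}
\end{center}

\vskip 20pt
\section{\bf Introduction}

In 1930, Szeg\H{o} \cite{szego} confirmed Poincar\'e's assertion that the ball has the least electrostatic capacity among bodies of given volume. In other words, a unit charge which spreads continuously has its largest equilibrium energy on the ball. Does the same hold for $N$ point charges, for every $N$?

In the plane, such questions are treated with the Riemann map. Let $K$ be a continuum, and let $f(z)=z+a_0+a_1z^{-1}+\cdots$ map $\{|z|>r\}$ conformally onto its exterior. If $F$ is continuous and plurisubharmonic on $\mathbb C^N$, then
\begin{equation}\label{eq:planar}
\frac1{2\pi}\int_0^{2\pi}F\big(e^{-it}f(e^{it}z_1),\dots,e^{-it}f(e^{it}z_N)\big)\dd t\geq F(z_1,\dots,z_N).
\end{equation}
Taking $F=\sum_{i<j}\log|z_i-z_j|$ (after truncation) shows that $K$ contains $N$ points whose product of distances is at least that of any $N$ points on the circle of radius $r$. See \cite{ps,pommerenke} for the use of conformal maps in such problems. For $n\geq3$, the only conformal maps of domains in $\R^n$ are M\"obius transformations. Hersch's harmonic transplantation \cite{hersch} is a partial substitute, but it transplants radial functions only, and not configurations of points.

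Let $n\geq2$. Write $k_p(x)=|x|^{-p}$ for $p>0$, $k_0(x)=-\log|x|$, and $k_p(x)=-|x|^{-p}$ for $p<0$. The \emph{$N$-point energy} of a compact set $K\subseteq\R^n$ is
\[
\mathcal E_p(K,N)=\inf_{x_1,\dots,x_N\in K}\ \sum_{i<j}k_p(x_i-x_j).
\]
For $p\in[0,n)$, let $V_p(K)$ be the infimum of $I_p(\mu)=\iint k_p(x-y)\dd\mu\dd\mu$ over probability measures on $K$. The \emph{Riesz $p$-capacity} is $\Cap_p(K)=V_p(K)^{-1/p}$, with $\Cap_0(K)=e^{-V_0(K)}$.

The Newtonian exponent $n-2$ plays a special role, and we abbreviate
\[
k=k_{n-2},\qquad r_K=\Cap_{n-2}(K).
\]
For a ball, $r_K$ is the radius. When $r_K>0$, let $\mu_K$ be the minimizer of $I_{n-2}$ and $U_K=k*\mu_K$ its potential. Let $\Omega_K$ be the unbounded component of $\R^n\setminus K$, and $\sigma_s$ the uniform probability measure on $\{|x|=s\}$.

Recently, Su, Sun and Xiong \cite{ssx} proved the P\'olya--Szeg\H{o} capacity ratio conjecture: balls maximize $\Cap_p/\Cap_{n-2}$ for $p\in(n-2,n)$. Another proof is due to Deng \cite{deng}. It is also shown in \cite{ssx} that balls maximize $\Cap_{n-2}/\Cap_0$ for $n\geq4$. These results belong to a program of Clark and Laugesen \cite{cl}. Their proofs compare potentials of continuous charges, and do not apply to finite configurations.

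\vskip3pt
In this paper, we show that \eqref{eq:planar} holds in every dimension and without any topological assumption, provided that the Riemann map is allowed to be random.

We first specify the test functions. Let $\mathcal A$ be the space of $n\times n$ matrices $tI+W$ with $t\in\R$ and $W^T=-W$. Put $J_0=I$, and list the matrices $e_ie_j^T-e_je_i^T$, $i<j$, as $J_1,\dots,J_d$. We declare $J_0,\dots,J_d$ to be an orthonormal basis of $\mathcal A$. Matrices act on $\bv=(v_1,\dots,v_N)\in(\R^n)^N$ entry by entry. Let $\mathcal S_N$ be the class of continuous $F:(\R^n)^N\to\R$ such that
\[
A\longmapsto F(\bx+A\bv)\quad\text{is subharmonic on $\mathcal A$ for all $\bx,\bv$.}
\]
For $n=2$ we have $\mathcal A=\mathbb C$, and $\mathcal S_N$ consists of the continuous plurisubharmonic functions. For every $n$, it contains the convex functions and the functions $h(\sum c_ix_i)$ with $c_i\in\R$ and $h$ continuous and subharmonic. It is closed under sums and exponentiation (Lemma~\ref{lem:class}).

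\begin{theorem}\label{thm:map}
Let $n\geq2$ and let $\mathcal K$ be a finite family of compact sets $K\subseteq\R^n$ with $r_K>0$. There exist, on one probability space, a uniformly distributed rotation $O\in SO(n)$ and jointly measurable random maps $\Psi_K:\{|x|\geq r_K\}\to\R^n$, $K\in\mathcal K$, with the following properties.
\begin{enumerate}
\item For each $x$, almost surely $U_K(\Psi_K(x))=k(x)$. Moreover, almost surely $\Psi_K(x)\in\Omega_K$ if $|x|>r_K$, and $\Psi_K(x)\in\partial\Omega_K\subseteq K$ if $|x|=r_K$.
\item Almost surely, $\Psi_K$ pushes $\sigma_{r_K}$ forward to $\mu_K$.
\item For all $N\geq1$, $F\in\mathcal S_N$, $K_1,\dots,K_N\in\mathcal K$ and $|x_i|\geq r_{K_i}$,
\[
\E\,F\big(O^{-1}\Psi_{K_1}(x_1),\dots,O^{-1}\Psi_{K_N}(x_N)\big)\geq F(x_1,\dots,x_N).
\]
\end{enumerate}
\end{theorem}

For a planar continuum one may take $\Psi_K(z)=f(Oz)$, and then (3) is \eqref{eq:planar}. The first application answers the opening question.

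\begin{theorem}\label{thm:points}
Let $n\geq2$, $N\geq2$ and $p\leq n-2$. If $K\subseteq\R^n$ is compact and $B$ is a closed ball with $\Cap_{n-2}(B)=\Cap_{n-2}(K)>0$, then
\begin{equation}\label{eq:points}
\mathcal E_p(K,N)\leq\mathcal E_p(B,N).
\end{equation}
The same inequality holds if instead $|B|=|K|>0$, and in that case equality occurs if and only if $K$ is a ball.
\end{theorem}

For $n=3$ and $p=1$, the right side of \eqref{eq:points} is the minimum in Thomson's problem. That minimum is unknown for most $N$, and the proof does not need it. At given capacity the range of $p$ is optimal. Indeed, for $p\in(n-2,n)$, \cite[Theorem~1.1]{ssx} and \eqref{eq:limit} below give the opposite strict inequality for large $N$, unless $K$ is the union of a ball and a polar set.

The second application concerns the symmetric decreasing rearrangement $f^*$.

\begin{theorem}\label{thm:rearr}
Let $n\geq2$, and let $F\in\mathcal S_N$ be nonnegative with $F(Q\bx)=F(\bx)$ for all $Q\in SO(n)$. If $f_1,\dots,f_N\geq0$ are measurable and $|\{f_i>t\}|<\infty$ for $t>0$, then
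\[
\int_{(\R^n)^N}F(\bx)\prod_{i=1}^Nf_i(x_i)\dd\bx\geq\int_{(\R^n)^N}F(\bx)\prod_{i=1}^Nf_i^*(x_i)\dd\bx .
\]
\end{theorem}

The Brascamp--Lieb--Luttinger inequality \cite{bll} treats products of attractive, that is, radially decreasing, kernels. Its method also covers convex integrands; see \cite{pp}. Theorem~\ref{thm:rearr} applies to repulsive products such as
\[
\prod_{i<j}|x_i-x_j|^{\gamma_{ij}}\quad\text{and}\quad
\exp\Big(-\sum_{i<j}\gamma_{ij}k_p(x_i-x_j)\Big),\qquad \gamma_{ij}\geq0,\ p\leq n-2.
\]
Thus, among containers of given volume, the ball minimizes the partition function of the Coulomb gas, for every number of particles and every temperature.

The case $N=2$ of Theorem~\ref{thm:map} already implies both capacity inequalities of \cite{ssx} (Corollary~\ref{cor:cap}). We do not classify the equality cases of \eqref{eq:points} at given capacity. We also do not settle the conjecture of \cite{cl} on $\Cap_q/\Cap_p$ when neither exponent is Newtonian.

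Here is the idea of the construction. Let $\rho$ be the function with $U_K=k(\rho e_1)$, and let $w=\rho\nabla\rho/|\nabla\rho|^2$. For a centered ball, $w(x)=x$. We move all points simultaneously by $dX=dM\,w(X)$ plus a drift, where $M$ is a single Brownian motion in $\mathcal A$. For the ball this flow is a random similarity $G$. In general, it carries level sets of $\rho$ to level sets and preserves their equilibrium measures (Lemma~\ref{lem:measure}). The key point is that $G^{-1}X$ is a \emph{martingale} which moves only in the directions used to define $\mathcal S_N$ (Lemma~\ref{lem:ito}). Running the flow from infinity down to $K$ produces $\Psi_K$.

The construction was suggested by convexity along Donaldson's geodesics \cite{donaldson}, which are built from level sets of harmonic functions. The use of conformal martingales \cite{gs} in place of analytic disks is familiar from complex analysis; see \cite{bs}.

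Section~\ref{sec:prelim} contains the preliminary lemmas. We prove Theorem~\ref{thm:map} in Section~\ref{sec:map}, and Theorems~\ref{thm:points} and~\ref{thm:rearr} in Section~\ref{sec:appl}. Section~\ref{sec:cap} returns to Riesz capacities.

\vskip15pt
\section{\bf Preliminaries}\label{sec:prelim}

Write $B_x(s)$ for the closed ball of radius $s$ about $x$, $o$ for the origin, and $\omega_n=|B_o(1)|$. For $s>0$, $k(s)$ denotes the value of $k$ on $\{|x|=s\}$. Push-forward is denoted by $\#$, and the total variation norm by $\|\cdot\|$.

We use the following classical facts; see \cite{landkof,bhs,ps}. If $r_K>0$, then $U_K\leq k(r_K)$ on $\R^n$. The inequality is strict on $\Omega_K$, and equality holds on $K$ outside a polar set. Being lower semicontinuous, $U_K$ is continuous wherever it equals $k(r_K)$. Capacity is continuous along decreasing sequences of compact sets. The isocapacitary inequality states that
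\begin{equation}\label{eq:iso}
|K|\leq\omega_nr_K^n .
\end{equation}
For infinite compact $K$ and $p\in[0,n)$,
\begin{equation}\label{eq:limit}
\tbinom N2^{-1}\mathcal E_p(K,N)\longrightarrow V_p(K)\quad\text{as }N\to\infty .
\end{equation}
Smooth submanifolds of codimension two are polar. Brownian motion started outside a polar set almost surely never meets it \cite{port-stone}.

Direct computation gives, for $v\in\R^n$,
\begin{equation}\label{eq:J}
\sum_{\alpha=0}^d(J_\alpha v)(J_\alpha v)^T=|v|^2I,\qquad\sum_{\alpha=0}^dJ_\alpha^2=(2-n)I.
\end{equation}

\begin{lemma}\label{lem:class}
\begin{enumerate}
\item The class $\mathcal S_N$ is closed under nonnegative linear combinations, composition with convex nondecreasing functions, and locally uniform limits. Each member is a locally uniform limit of smooth members.
\item It contains the convex functions, and $h(\sum c_ix_i)$ for every continuous subharmonic $h$. Each member is subharmonic in each variable $x_i$.
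\item If $F\in\mathcal S_N$, $t>0$ and $Q\in SO(n)$, then $F(tQ\,\cdot)\in\mathcal S_N$. If $F$ is also smooth, then
\begin{equation}\label{eq:hess}
\sum_{\alpha=0}^dD^2F(\bx)\big[Q^{-1}J_\alpha Q\bv,\,Q^{-1}J_\alpha Q\bv\big]\geq0 .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The closure properties are those of subharmonic functions. The class is translation invariant, so it is preserved by mollification. This gives (1).

Convex functions clearly belong to $\mathcal S_N$. For smooth $h$, by \eqref{eq:J}, the Laplacian of $A\mapsto h(x+Av)$ is $|v|^2\Delta h(x+Av)$. After mollification this proves the other assertions of (2); for the last one, take $\bv$ with a single nonzero entry.

Finally, $A\mapsto Q^{-1}AQ$ is a linear isometry of $\mathcal A$, which gives (3).
\end{proof}

Fix a compact set $K\subseteq B_o(L)$ with $r=r_K>0$, and drop the index $K$. Define $\rho:\R^n\to[r,\infty)$ by $k(\rho)=U$. The triangle inequality gives
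\begin{equation}\label{eq:rho}
\big|\rho(x)-|x|\big|\leq L .
\end{equation}
On the open set $D=\{x\in\Omega:\nabla U(x)\neq0\}$, put
\[
g=\log\rho,\qquad w=\frac{\nabla g}{|\nabla g|^2},\qquad m=\rho^{2-n}|\nabla g|^2 .
\]
For $a\geq r$, the function $\min\{U,k(a)\}$ is superharmonic and equals $U$ near infinity. Hence it is the potential of a probability measure $\mu_a$, and $\mu_r=\mu_K$.

\begin{lemma}\label{lem:potential}
\begin{enumerate}
\item The set $P=(\Omega\setminus D)\cup\{y\in K:\rho(y)>r\}$ is polar.
\item As $a\downarrow r$, $\mu_a\to\mu_K$ weakly. For $a>r$,
\begin{equation}\label{eq:flux}
\mu_a|_D=\frac{m}{n\omega_n|\nabla g|}\,\mathcal H^{n-1}|_{D\cap\{\rho=a\}} .
\end{equation}
\item The set $D$ contains a neighborhood of infinity, on which
\begin{equation}\label{eq:lip}
|w(x)-w(y)-(x-y)|\leq\frac{C|x-y|}{\min\{|x|,|y|\}} .
\end{equation}
Moreover, $\mu_a(D)=1$ for large $a$.
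\item There is a Lipschitz map $\Theta$, defined for large $|y|$, such that $\rho(\Theta(y))=|y|$, $|\Theta(y)-y|\leq L$, and $\|\Theta_\#\sigma_a-\mu_a\|\to0$ as $a\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $x\in\Omega\setminus D$. Since $U$ is analytic and nonconstant on $\Omega$, some partial derivative $u$ of $U$, possibly $U$ itself, satisfies $\nabla u(x)=0$ and $D^2u(x)\neq0$. A nonzero traceless symmetric matrix has rank at least two. So $\{\nabla u=0,\ D^2u\neq0\}$ lies locally in a submanifold of codimension two. Countably many such submanifolds cover $\Omega\setminus D$. The second part of $P$ is polar by the facts recalled above.

(2) The potentials of $\mu_a$ increase to $U$ as $a\downarrow r$, and their supports stay bounded. This gives the convergence. In $D$, the measure $\mu_a$ is given by the jump of the normal derivative of its potential across $\{\rho=a\}$. Its density is therefore $(n\omega_n)^{-1}\rho^{1-n}|\nabla\rho|$, which is \eqref{eq:flux}.

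(3) Differentiating $U$ under the integral sign, we obtain
\begin{equation}\label{eq:asym}
\nabla^j\big(g-\log|x|\big)=O(|x|^{-1-j}),\qquad j=0,1,2 .
\end{equation}
So $\nabla g\neq0$ near infinity, and the derivative of $w$ is $I+O(|x|^{-1})$. Two points $x,y$ can be joined within $\{|z|\geq\min\{|x|,|y|\}\}$ by a path of length at most $\frac\pi2|x-y|$. This yields \eqref{eq:lip}. By \eqref{eq:rho}, the potential of $\mu_a$ is constant on $\{|x|<a-L\}$, and this ball contains $\R^n\setminus D$ for large $a$.

(4) By \eqref{eq:asym}, $\rho$ increases along rays near infinity, and the map $x\mapsto\rho(x)x/|x|$ has derivative $I+O(|x|^{-1})$. Let $\Theta$ be its inverse. Both $\Theta_\#\sigma_a$ and $\mu_a$ have density $(n\omega_n)^{-1}a^{1-n}(1+O(a^{-1}))$ on $\{\rho=a\}$. Together with \eqref{eq:rho}, this proves (4).
\end{proof}

We shall use standard stochastic calculus \cite{ry}, and the local flow theorem \cite[Sections~4.7--4.8]{kunita} in the following form. Consider a stochastic differential equation with smooth coefficients on an open set. Let $X_t(y)$ be its solution from $y$, up to the time $\zeta(y)$ at which it leaves every compact subset. The solutions can be chosen so that, almost surely, the set $\{(t,y):t<\zeta(y)\}$ is open, $X$ and its derivative in $y$ are continuous there, and every $X_t$ is a diffeomorphism of $\{\zeta>t\}$ onto an open set.

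\vskip15pt
\section{\bf Proof of Theorem~\ref{thm:map}}\label{sec:map}

Let $\beta^0,\dots,\beta^d$ be independent standard Brownian motions. Put
\[
M_t=\sum_{\alpha=0}^d\beta_t^\alpha J_\alpha,\qquad b_t=\beta^0_t-\frac{n-2}2\,t .
\]
Let $Q_t\in SO(n)$ solve the Stratonovich equation $dQ=\sum_{\alpha\geq1}J_\alpha Q\circ d\beta^\alpha$ with $Q_0=I$, and let $G_t=e^{b_t}Q_t$. By It\^o's formula and \eqref{eq:J},
\begin{equation}\label{eq:G}
dG=dM\,G-(n-2)G\dd t,\qquad d(G^{-1})=-G^{-1}dM .
\end{equation}
For $\lambda>1$, let $\tau_\lambda=\inf\{t:e^{b_t}=1/\lambda\}$. This time is almost surely finite, because $b$ has nonpositive drift.

For $K$ as in Section~\ref{sec:prelim}, let $X_t(y)$, $t<\zeta(y)$, be the local flow on $D$ of the It\^o equation
\begin{equation}\label{eq:sde}
dX=dM\,w(X)-(n-2)w(X)\dd t,\qquad X_0=y .
\end{equation}
The same Brownian motions are used for all starting points and all sets $K$.

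\begin{lemma}\label{lem:ito}
Almost surely, for all $y\in D$ and $t<\zeta(y)$,
\begin{equation}\label{eq:invariants}
\rho(X_t(y))=e^{b_t}\rho(y),\qquad m(X_t(y))\det\nabla X_t(y)=m(y).
\end{equation}
Moreover, $Y_t=G_t^{-1}X_t(y)$ satisfies
\begin{equation}\label{eq:Y}
dY=\sum_{\alpha=0}^dQ^{-1}J_\alpha Q\,v\dd\beta^\alpha,\qquad\text{where } v=G^{-1}\big(w(X)-X\big).
\end{equation}
\end{lemma}

\begin{proof}
Consider the vector fields $w_\alpha=J_\alpha w$. Since $mw=\rho^{1-n}\nabla\rho$ is a constant multiple of $\nabla U$, and $D^2U$ is symmetric and traceless, we have
\begin{equation}\label{eq:div}
\dv(mw_\alpha)=0,\qquad\alpha=0,\dots,d .
\end{equation}
By \eqref{eq:div}, \eqref{eq:J} and $m|w|^2=\rho^{2-n}$, every smooth $\phi$ satisfies
\[
\sum_\alpha(w_\alpha\cdot\nabla)^2\phi=\frac1m\dv(\rho^{2-n}\nabla\phi)=|w|^2\Delta\phi-(n-2)\,w\cdot\nabla\phi .
\]
Taking $\phi$ linear gives $\sum_\alpha(w_\alpha\cdot\nabla)w_\alpha=-(n-2)w$. Hence the Stratonovich form of \eqref{eq:sde} is
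\[
dX=w_0(X)\circ db+\sum_{\alpha\geq1}w_\alpha(X)\circ d\beta^\alpha .
\]
Now $w_0\cdot\nabla g=1$ and $w_\alpha\cdot\nabla g=0$ for $\alpha\geq1$, so $dg(X)=db$. By Liouville's formula, $\log(m(X)\det\nabla X)$ has Stratonovich coefficients $m^{-1}\dv(mw_\alpha)$, which vanish. This proves \eqref{eq:invariants} almost surely for each $y$, and then for all $y$ by continuity.

Finally, $(dM)^2=(2-n)I\dd t$ by \eqref{eq:J}. The product rule and \eqref{eq:G} give
\begin{align*}
dY&=-G^{-1}dM\,X+G^{-1}\big(dM\,w-(n-2)w\dd t\big)-G^{-1}(dM)^2w\\
&=G^{-1}dM\,(w-X),
\end{align*}
where $w=w(X)$. This is \eqref{eq:Y}.
\end{proof}

Define $\Phi^\lambda(y)=\lim_{t\uparrow\tau_\lambda}X_t(y)$ if $\zeta(y)\geq\tau_\lambda$ and the limit exists, and $\Phi^\lambda(y)=o$ otherwise. This is a jointly measurable random map.

\begin{lemma}\label{lem:flow}
Let $\lambda>1$.
\begin{enumerate}
\item Let $y\in D$ with $\rho(y)\geq\lambda r$. Almost surely, $\zeta(y)\geq\tau_\lambda$, the above limit exists, and $\rho(\Phi^\lambda(y))=\rho(y)/\lambda$. Moreover, $\zeta(y)>\tau_\lambda$ if $\rho(y)>\lambda r$, and $\Phi^\lambda(y)\in\partial\Omega$ if $\rho(y)=\lambda r$.
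\item If $y_i\in D_{K_i}$, $\rho_{K_i}(y_i)\geq\lambda r_{K_i}$ and $F\in\mathcal S_N$, then
\[
\E\,F\big(G_{\tau_\lambda}^{-1}\Phi^\lambda_{K_1}(y_1),\dots,G_{\tau_\lambda}^{-1}\Phi^\lambda_{K_N}(y_N)\big)\geq F(y_1,\dots,y_N).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $T=\min\{\zeta(y),\tau_\lambda\}$. For $t<T$, \eqref{eq:rho} and \eqref{eq:invariants} give
\[
|Y_t|\leq e^{-b_t}\big(\rho(X_t)+L\big)\leq\rho(y)+\lambda L .
\]
So $Y$ is a bounded local martingale on $[0,T)$, and it converges as $t\uparrow T$. Therefore $X_t$ converges to a point $X_*\in\overline\Omega$.

We claim that $X_*\notin P$ almost surely. Fix an integer $j$. By Girsanov's theorem, there is an equivalent probability under which $M_t-(n-2)tI$, $t\leq j$, is a standard Brownian motion in $\mathcal A$. Under this probability, \eqref{eq:sde} and \eqref{eq:J} show that $X$ is a local martingale up to time $\min\{T,j\}$, with covariation matrix $\big(\int_0^t|w(X_s)|^2\dd s\big)I$. Hence it is a time change of an $n$-dimensional Brownian motion started at $y$. Since $X$ converges, the new clock stays bounded. So on $\{T\leq j\}$ the point $X_*$ lies on the Brownian path, and Lemma~\ref{lem:potential}(1) gives $X_*\notin P$. Letting $j\to\infty$ proves the claim.

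It follows that $\rho$ is continuous at $X_*$, and thus $\rho(X_*)=e^{b_T}\rho(y)$. If $X_*\in D$, then $\zeta(y)>T=\tau_\lambda$ and $\rho(y)/\lambda=\rho(X_*)>r$. Otherwise $X_*\in\partial\Omega$ and $e^{b_T}\rho(y)=r$. Since $e^{b_T}\geq1/\lambda$, this forces $T=\tau_\lambda$ and $\rho(y)=\lambda r$.

(2) By Lemma~\ref{lem:class}(1) and the above bound on $Y$, we may assume that $F$ is smooth. Let $\mathbf Y$ be the $N$-tuple of processes \eqref{eq:Y} started from $y_1,\dots,y_N$. By It\^o's formula, the drift of $F(\mathbf Y)$ is half the sum in \eqref{eq:hess}. So $F(\mathbf Y)$ is a bounded local submartingale on $[0,\tau_\lambda)$. Optional stopping and bounded convergence give the inequality.
\end{proof}

\begin{lemma}\label{lem:measure}
If $\mu_a(D)=1$ and $1<\lambda\leq a/r$, then $\Phi^\lambda_\#\mu_a=\mu_{a/\lambda}$ almost surely.
\end{lemma}

\begin{proof}
\textbf{Case 1.} Let $\lambda<a/r$. By Lemma~\ref{lem:flow}(1) and Fubini's theorem, the open set $\{\zeta>\tau_\lambda\}$ almost surely has full $\mu_a$-measure. On this set $\Phi^\lambda$ is a diffeomorphism onto an open subset of $D$. By \eqref{eq:invariants}, it preserves the measure $m\dd x$ and changes $g$ by a constant. By the coarea formula and continuity, it preserves the measures $m|\nabla g|^{-1}\mathcal H^{n-1}$ on the level sets of $g$. Since it is injective, \eqref{eq:flux} gives $\Phi^\lambda_\#\mu_a\leq\mu_{a/\lambda}$. Both sides are probability measures, so they are equal.

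\textbf{Case 2.} Let $\lambda=a/r$. Choose $\lambda_j\uparrow\lambda$ with $\lambda_j<\lambda$, so that $\tau_{\lambda_j}\uparrow\tau_\lambda$. By Lemma~\ref{lem:flow}(1) and Fubini's theorem, almost surely $\Phi^{\lambda_j}\to\Phi^\lambda$ holds $\mu_a$-almost everywhere. Now apply Case 1 and Lemma~\ref{lem:potential}(2).
\end{proof}

The next estimate allows us to start the flow at infinity.

\begin{lemma}\label{lem:tight}
Let $S\geq2$ be sufficiently large, depending only on $K$. If $R>S$ and $\rho(y),\rho(y')\geq Rr$, then
\[
\E\big|\Phi^{R/S}(y)-\Phi^{R/S}(y')\big|^{2n}\leq2\,(S/R)^{2n}|y-y'|^{2n}.
\]
\end{lemma}

\begin{proof}
Write $\tau=\tau_{R/S}$, $s_t=Re^{b_t}$ and $Z_t=G_t^{-1}(X_t(y)-X_t(y'))$. For $t\leq\tau$ we have $s_t\geq S$, and both solutions have norm at least $s_tr-L\geq s_tr/2$. By \eqref{eq:Y} and \eqref{eq:lip},
\[
dZ=\sum_\alpha Q^{-1}J_\alpha Q\,v\dd\beta^\alpha\qquad\text{with }|v|\leq C|Z|/s .
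\]
Also $d(s^{-1})=s^{-1}\big(-d\beta^0+\frac{n-1}2\dd t\big)$. By It\^o's formula, the drift of $(1-s^{-1})|Z|^{2n}$ is at most
\[
\Big(-\frac{n-1}{2s}+\frac{C'}{s^2}\Big)|Z|^{2n},
\]
where $C'$ depends only on $K$ and $n$. For large $S$, this process is therefore a nonnegative local supermartingale up to time $\tau$. Hence $\E|Z_\tau|^{2n}\leq2|y-y'|^{2n}$. Since $G_\tau=(S/R)Q_\tau$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:map}]
Fix $S$ so large that for every $K\in\mathcal K$, Lemma~\ref{lem:tight} applies, and Lemma~\ref{lem:potential}(3),(4) apply at all levels $a\geq Sr_K$.

\textbf{Step 1.} Flow between two distant levels.

Let $O_0$ be a uniform rotation independent of the Brownian motions. For $R>S$ and $|x|\geq r_K$, define
\[
O^R=Q_{\tau_{R/S}}O_0,\qquad\psi^R_K(x)=\Phi^{R/S}_K\big(\Theta_K(RO_0x)\big).
\]
Then $O^R$ is uniform. Since $\Theta_K$ is Lipschitz, Lemma~\ref{lem:tight} gives
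\begin{equation}\label{eq:kolm}
\E|\psi_K^R(x)-\psi_K^R(x')|^{2n}\leq C|x-x'|^{2n},
\end{equation}
with $C$ independent of $R$. By Kolmogorov's criterion, we may replace $\psi_K^R$ by a continuous modification. By Fubini's theorem, this almost surely leaves the push-forward of $\sigma_{r_K}$ unchanged. Lemmas~\ref{lem:flow}(1) and~\ref{lem:measure} show that almost surely
\begin{gather}
\rho_K(\psi_K^R(x))=S|x|\quad\text{for all }x,\label{eq:a}\\
\|(\psi_K^R)_\#\sigma_{r_K}-\mu_{Sr_K}\|\leq\|(\Theta_K)_\#\sigma_{Rr_K}-\mu_{Rr_K}\| .\label{eq:b}
\end{gather}
Note that $SO^R=G_{\tau_{R/S}}RO_0$. Condition on $O_0$, and apply Lemma~\ref{lem:flow}(2) to $F((RO_0)^{-1}\,\cdot)\in\mathcal S_N$. We obtain
\begin{equation}\label{eq:c}
\E\,F\Big(\big((SO^R)^{-1}\psi^R_{K_i}(x_i)\big)_{i}\Big)\geq\E\,F\Big(\big((RO_0)^{-1}\Theta_{K_i}(RO_0x_i)\big)_{i}\Big).
\end{equation}

\textbf{Step 2.} Let $R\to\infty$.

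By \eqref{eq:a} and \eqref{eq:rho}, the maps $\psi^R_K$ are locally bounded, uniformly in $R$. By \eqref{eq:kolm} and Kolmogorov's tightness criterion \cite[Section~1.4]{kunita}, the laws of $(O^R,(\psi_K^R)_{K\in\mathcal K})$ are tight for locally uniform convergence. Let $(O_1,(\psi_K))$ be a limit in law along a sequence $R\to\infty$. Then $O_1$ is uniform.

By Lemma~\ref{lem:potential}(4), the right side of \eqref{eq:b} tends to $0$, and that of \eqref{eq:c} tends to $F(x_1,\dots,x_N)$. Condition \eqref{eq:a} is closed, and $\psi_\#\sigma_{r_K}$ depends weakly continuously on $\psi$. Hence almost surely
\begin{equation}\label{eq:ab}
\rho_K(\psi_K(x))=S|x|\ \text{ for all }x,\qquad(\psi_K)_\#\sigma_{r_K}=\mu_{Sr_K},
\end{equation}
and for all $F$, $K_i$ and $x_i$ as in the theorem,
\begin{equation}\label{eq:cc}
\E\,F\Big(\big((SO_1)^{-1}\psi_{K_i}(x_i)\big)_{i}\Big)\geq F(x_1,\dots,x_N).
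\end{equation}

\textbf{Step 3.} Flow down to $K$.

Take new Brownian motions, independent of $(O_1,(\psi_K))$, and define
\[
O=Q_{\tau_S}O_1,\qquad\Psi_K=\Phi_K^S\circ\psi_K .
\]
The rotation $O$ is uniform. By \eqref{eq:ab}, property (1) follows from Lemma~\ref{lem:flow}(1), and property (2) from Lemma~\ref{lem:measure}. Finally, $O^{-1}=(SO_1)^{-1}G_{\tau_S}^{-1}$. Conditioning on $(O_1,(\psi_K))$ and applying Lemma~\ref{lem:flow}(2), we get
\[
\E\,F\Big(\big(O^{-1}\Psi_{K_i}(x_i)\big)_{i}\Big)\geq\E\,F\Big(\big((SO_1)^{-1}\psi_{K_i}(x_i)\big)_{i}\Big).
\]
Together with \eqref{eq:cc}, this is property (3).
\end{proof}

\vskip15pt
\section{\bf Proofs of Theorems~\ref{thm:points} and~\ref{thm:rearr}}\label{sec:appl}

\begin{proof}[Proof of Theorem~\ref{thm:points}]
\textbf{Step 1.} Prove the inequalities.

Let $B=B_o(r_K)$, and let $x_1,\dots,x_N\in B$ attain $\mathcal E_p(B,N)$. Since $p\leq n-2$, the kernel $k_p$ is superharmonic on $\R^n$. By the minimum principle, applied to one point at a time, we may assume that all $x_i$ lie on $\partial B$.

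For $t\in\R$, the function $F(\mathbf y)=-\sum_{i<j}\min\{k_p(y_i-y_j),t\}$ is rotation invariant, and belongs to $\mathcal S_N$ by Lemma~\ref{lem:class}. Apply Theorem~\ref{thm:map}(3) and let $t\to\infty$. By monotone convergence,
\[
\E\sum_{i<j}k_p\big(\Psi_K(x_i)-\Psi_K(x_j)\big)\leq\sum_{i<j}k_p(x_i-x_j)=\mathcal E_p(B,N).
\]
Almost surely all the points $\Psi_K(x_i)$ lie in $K$, so \eqref{eq:points} follows.

By scaling, $\mathcal E_p(B_o(s),N)$ is strictly decreasing in $s$. Hence \eqref{eq:iso} gives the inequality for the ball of the same volume.

\textbf{Step 2.} Determine the equality case at given volume.

Balls give equality. Conversely, equality forces $|K|=\omega_nr_K^n$ by Step 1. Let $B=B_o(r_K)$. Since $|K|=|B|$, Watanabe's theorem \cite{watanabe} gives $\Cap_{n-1}(K)\geq\Cap_{n-1}(B)$. By \cite[Theorem~1.1]{ssx}, the reverse inequality holds, with equality only if $K$ contains a ball whose complement in $K$ is polar. So, after a translation, $B\subseteq K$.

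Suppose that $z\in K\setminus B$. Rotate the configuration of Step 1 so that $x_1=r_Kz/|z|$. Replacing $x_1$ by $z$ strictly increases its distance from every other $x_j$. Then $\mathcal E_p(K,N)<\mathcal E_p(B,N)$, a contradiction. Hence $K=B$.
\end{proof}

For Theorem~\ref{thm:rearr}, we first treat equilibrium measures.

\begin{lemma}\label{lem:product}
If $F\in\mathcal S_N$ is rotation invariant and $K_1,\dots,K_N$ are compact sets with $r_i=r_{K_i}>0$, then
\[
\int F\dd\mu_{K_1}\cdots d\mu_{K_N}\geq\int F\dd\sigma_{r_1}\cdots d\sigma_{r_N}.
\]
\end{lemma}

\begin{proof}
Integrate Theorem~\ref{thm:map}(3) against $\sigma_{r_1}\otimes\cdots\otimes\sigma_{r_N}$. Then use the rotation invariance of $F$, Fubini's theorem and Theorem~\ref{thm:map}(2).
\end{proof}

The next lemma passes from equilibrium measures to densities.

\begin{lemma}\label{lem:pass}
Let $H:\R^n\to[0,\infty]$ be Borel and $\Lambda:(0,\infty)\to[0,\infty]$ be nondecreasing. Assume that $\int H\dd\mu_K\geq\Lambda(r_K)$ for every compact $K$ with $r_K>0$. Then for every $f$ as in Theorem~\ref{thm:rearr},
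\[
\int_{\R^n}f(x)H(x)\dd x\geq\int_{\R^n}f^*(x)\Lambda(|x|)\dd x .
\]
\end{lemma}

\begin{proof}
Let $t>0$, and let $K\subseteq\{H\leq t\}$ be compact with $|K|=\omega_ns^n>0$. By \eqref{eq:iso}, $\Lambda(s)\leq\Lambda(r_K)\leq t$. Taking the supremum over $K$ gives $|\{H\leq t\}|\leq|\{\Lambda(|x|)\leq t\}|$. Let $E$ have finite measure, and let $E^*$ be the centered ball of the same volume. Then
\[
|E\cap\{H>t\}|\geq\big(|E|-|\{\Lambda(|x|)\leq t\}|\big)_+=|E^*\cap\{\Lambda(|x|)>t\}| .
\]
Take $E=\{f>u\}$, and integrate over $t,u>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rearr}]
We prove by downward induction on $j$ that for all compact sets $K_1,\dots,K_j$ with $r_i=r_{K_i}>0$,
\begin{equation}\label{eq:induct}
\int F\prod_{i\leq j}d\mu_{K_i}(x_i)\prod_{i>j}f_i(x_i)\dd x_i\geq\int F\prod_{i\leq j}d\sigma_{r_i}(x_i)\prod_{i>j}f_i^*(x_i)\dd x_i .
\end{equation}
The case $j=N$ is Lemma~\ref{lem:product}, and the case $j=0$ is the theorem.

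Assume \eqref{eq:induct} for some $j\geq1$, and fix $K_1,\dots,K_{j-1}$. Let $H(x)$ be the left side with $\mu_{K_j}$ replaced by the Dirac measure at $x$. Let $\Lambda(s)$ be the right side with $\sigma_{r_j}$ replaced by $\sigma_s$. Since $F$ is subharmonic in $x_j$, the function $\Lambda$ is nondecreasing. The hypothesis of Lemma~\ref{lem:pass} is exactly \eqref{eq:induct}. As $f_j^*$ is radial, its conclusion for $f=f_j$ is \eqref{eq:induct} with $j-1$ in place of $j$.
\end{proof}

\vskip15pt
\section{\bf Riesz capacities}\label{sec:cap}

We finally show how the capacity ratio inequalities follow from the two-point case of Lemma~\ref{lem:product}. Part (2) below is the inequality of \cite[Theorem~1.1]{ssx} and \cite{deng}. Part (1) with $p=0$ and $n\geq4$ is the inequality of \cite[Theorem~1.2]{ssx}.

\begin{corollary}\label{cor:cap}
Let $K\subseteq\R^n$ be compact with $r_K>0$, and let $B=B_o(r_K)$.
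\begin{enumerate}
\item If $p\in[0,n-2]$, then $\Cap_p(K)\geq\Cap_p(B)$.
\item If $p\in(n-2,n)$, then $\Cap_p(K)\leq\Cap_p(B)$.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) Apply Lemma~\ref{lem:product} to $-\min\{k_p(x_1-x_2),t\}$ and let $t\to\infty$. This gives $V_p(K)\leq I_p(\mu_K)\leq I_p(\sigma_{r_K})$. In this range $\sigma_{r_K}$ is the $p$-equilibrium measure of $B$ \cite{bhs}, so the last term is $V_p(B)$.

(2) For $t\leq\infty$, write $W_t(\nu)=\iint\min\{k(x-y),t\}\dd\nu\dd\nu$.

\textbf{Step 1.} Compare mixtures over nested sets.

Call a finite convex combination $\nu=\sum a_j\mu_{K_j}$ a \emph{chain} if $K_1\supseteq K_2\supseteq\cdots$, and put $\widetilde\nu=\sum a_j\sigma_{r_{K_j}}$. For $i\leq j$, the mutual Newtonian energy of $\mu_{K_i}$ and $\mu_{K_j}$ is $k(r_{K_i})$, as it is for the corresponding spheres. Together with Lemma~\ref{lem:product}, this gives
\begin{equation}\label{eq:chain}
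W_\infty(\nu)=W_\infty(\widetilde\nu),\qquad W_t(\nu)\leq W_t(\widetilde\nu)\quad\text{for }t\in\R .
\end{equation}

\textbf{Step 2.} Approximate a smooth measure by chains.

We may assume that $V_p(K)<\infty$. Let $\eta$ be a mollification at scale $\delta$ of the $p$-equilibrium measure of $K$. By convexity and translation invariance of the energy, $I_p(\eta)\leq V_p(K)$.

Divide $\R^n$ into cubes of side $\varepsilon<\delta/\sqrt n$. In each cube of positive $\eta$-mass, place a concentric ball of radius $\varepsilon/4$, and assign that mass to it. All these balls lie in $K'=K+B_o(2\delta)$.

Let $E$ be a union of some of the balls. On each of their spheres, $\mu_E$ has a positive density whose maximum is at most $C_n$ times its minimum. Indeed, $k(r_E)-U_E$ is positive and harmonic in the concentric shell with radii $\varepsilon/4$ and $3\varepsilon/4$, and vanishes on the inner sphere. The claim follows from Harnack's inequality on the sphere of radius $\varepsilon/2$, and comparison with radial harmonic functions.

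Let $K_1$ be the union of all the balls. Take the largest multiple of $\mu_{K_1}$ which exceeds none of the assigned masses, and subtract it from them. Discard the exhausted balls, call the remaining union $K_2$, and repeat. After finitely many steps we obtain a chain $\nu_\varepsilon$ which gives each cube its $\eta$-mass.

Then $\nu_\varepsilon\to\eta$ weakly as $\varepsilon\to0$. The density bound gives $\nu_\varepsilon(B_x(s))\leq Cs^{n-1}$ for $s\leq1$, with $C$ independent of $x$ and $\varepsilon$. So $k(x-y)$ is uniformly integrable with respect to $\nu_\varepsilon\otimes\nu_\varepsilon$, and $W_t(\nu_\varepsilon)\to W_t(\eta)$ for every $t\leq\infty$.

\textbf{Step 3.} Pass to the limit.

A subsequence of $\widetilde\nu_\varepsilon$ converges weakly to a probability measure $\widetilde\eta$ on $B_o(r_{K'})$. By \eqref{eq:chain} and lower semicontinuity, $W_\infty(\widetilde\eta)\leq W_\infty(\eta)$, while $W_t(\widetilde\eta)\geq W_t(\eta)$ for $t\in\R$.

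Write $k_p=\varphi(k)$, where $\varphi(u)=u_+^{p/(n-2)}$ if $n\geq3$, and $\varphi(u)=e^{pu}$ if $n=2$. Then $\varphi''\geq0$ and $\varphi(u)=\int_\R(u-\min\{u,t\})\varphi''(t)\dd t$. Therefore
\begin{align*}
V_p(B_o(r_{K'}))\leq I_p(\widetilde\eta)&=\int_\R\big(W_\infty(\widetilde\eta)-W_t(\widetilde\eta)\big)\varphi''(t)\dd t\\
&\leq I_p(\eta)\leq V_p(K).
\end{align*}
As $\delta\to0$ we have $r_{K'}\to r_K$, and (2) follows.
\end{proof}

\end{document}
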